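\documentclass[11pt,reqno]{amsart}
\usepackage[text={160mm, 235mm},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, citecolor=blue, urlcolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{Problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Diag}{diag}

\begin{document}

\title{Stably rational and stably birational cubic hypersurfaces}
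\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $3$-dimensional family of smooth cubic threefolds $X$ such that $X\times\P^2$ is rational. By a theorem of Gong--Xu, $\P^2$ cannot be replaced by $\P^1$. We also prove that a smooth cubic hypersurface of dimension at least three which is invariant under $\Diag(\omega,\omega^2,1,\dots,1)$ is stably birational to its quotient, where $\omega$ is a primitive cube root of unity. In particular, the Fermat cubic threefold is stably birational to infinitely many pairwise non-birational smooth cubic threefolds.
\end{abstract}

\maketitle

\section{Introduction}
Two varieties are stably birational if they become birational after multiplication by projective spaces, and a variety is stably rational if it is stably birational to a point. For smooth complex cubic threefolds, the birational classification was settled by Clemens--Griffiths \cite{CG72}: none of them is rational, and birational ones are isomorphic. The stable classification is only beginning to be understood. Voisin \cite{Voi17} and Colliot-Th\'el\`ene \cite{CT17} found many universally ${\rm CH}_0$-trivial cubics. Yang--Yu--Zhu \cite{YYZ25} found a $2$-dimensional family of cubic threefolds with unirational parametrizations of coprime degrees, by studying quotients by groups of order $3$ and $9$. In the opposite direction, a very general cubic threefold is not stably rational, by Engel--de Gaay Fortman--Schreieder \cite{EdGFS25}, and it is not stably birational to any other smooth cubic threefold, by Voisin \cite{Voi26}.

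The first stably rational smooth cubic threefolds are due to Tschinkel--Zhang \cite{TZ26}. Their examples $X$ are birational to fibrations in quartic del Pezzo surfaces, and their proof shows that $X\times\P^{11}$ is rational. Gong--Xu \cite{GX26} then proved that $X\times\P^1$ is irrational for every smooth cubic threefold $X$. These results leave the following problem.

\begin{Problem}
What is the least $m$ such that $X\times\P^m$ is rational for some smooth cubic threefold $X$? Are there stable birational equivalences between smooth cubics which do not come from birational maps or from a known stable rationality?
\end{Problem}

Our first result answers the first question.

\begin{theorem}\label{thm:main}
There is a $3$-dimensional family of smooth cubic threefolds $X$ such that $X\times\P^m$ is rational if and only if $m\geq 2$.
\end{theorem}

The family is explicit, and the same equation gives smooth cubics $X$ of every dimension $n\geq3$ with $X\times\P^2$ rational (Theorem \ref{thm:family}). More generally, $S\times\P^2$ is rational for every stably rational quartic del Pezzo surface $S$ over a field of characteristic zero (Corollary \ref{cor:dP4}). This applies to the examples of \cite{TZ26}.

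For the second question, let $\omega$ be a primitive cube root of unity and let $G$ be the group of order $3$ generated by $\Diag(\omega,\omega^2,1,\dots,1)$. Consider the cubic hypersurfaces
\begin{equation}\label{eq:pair}
X=\{x_1^3+x_2^3+l\,x_1x_2+h=0\},\qquad X'=\{x_1x_2(x_1+x_2+l)+h=0\}
\end{equation}
in $\P^{n+1}$, where $l$ and $h$ are a linear and a cubic form in $x_3,\dots,x_{n+2}$. Yang--Yu--Zhu \cite[Theorem 2.10]{YYZ25} showed that if $X$ is smooth, then $X'$ is smooth and birational to $X/G$. We prove that passing to this quotient preserves the stable birational type.

\begin{theorem}\label{thm:quot}
Let $n\geq3$ and let $X$ be a smooth cubic hypersurface as in \eqref{eq:pair}. Then $X\times\P^5$ is birational to $X'\times\P^5$.
\end{theorem}

For the cubics with separated variables studied in \cite{CT17} and \cite[Theorem 1.2]{YYZ25}, Theorem \ref{thm:quot} can be applied infinitely many times.

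\begin{theorem}\label{thm:isog}
Let $n\geq3$ and fix a smooth cubic form $h(x_4,\dots,x_{n+2})$. For a smooth ternary cubic form $f(x_1,x_2,x_3)$, put $C_f=\{f=0\}\subset\P^2$ and $X_f=\{f+h=0\}\subset\P^{n+1}$. If $C_f$ and $C_{f'}$ are related by an isogeny whose degree is a power of $3$, then $X_f\times\P^5$ is birational to $X_{f'}\times\P^5$.

Consequently, every stable birational class in the family $\{X_f\}$ is dense in this family for the Euclidean topology. In particular, the Fermat cubic $n$-fold is stably birational to infinitely many pairwise non-isomorphic smooth cubic $n$-folds. For $n=3$ these are pairwise non-birational.
\end{theorem}

Let us describe the proofs. They belong to the torsor method of Colliot-Th\'el\`ene--Sansuc \cite{CTS87}, which produced the first stably rational irrational varieties \cite{BCTSSD85}. For the Ch\^atelet surfaces used there, Shepherd-Barron \cite{SB04} showed that two extra variables suffice. Tschinkel--Zhang work with the universal torsor of a quartic del Pezzo surface, which has dimension $8$. We use only twelve of the sixteen lines and a torus of dimension $2$. The resulting fourfold satisfies four bilinear equations in $(\P^2)^4$, and these become linear after projection from a point (Theorem \ref{thm:dP4}).

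For Theorem \ref{thm:quot}, we fibre $X$ and $X'$ in Ch\^atelet surfaces $S_+$ and $S_-$ over a common base. Each surface carries a quaternion algebra defined over a cubic algebra, and a $3$-isogeny of elliptic curves matches the two algebras. We then consider a variety over $S_+\times S_-$ which splits their difference. It is rational over the function field of either factor (Theorem \ref{thm:chatelet}).

We do not settle whether stably rational cubic threefolds are dense in moduli, a possibility raised in \cite[Section 5]{TZ26}. Nor do we decide the stable rationality of the cubics in Theorem \ref{thm:isog}. The following questions seem to be the natural next steps.

\begin{question}
Is one of the threefolds $f(x_1,x_2,x_3)+x_4^3+x_5^3=0$, with $f$ smooth, stably rational?
\end{question}

By Theorem \ref{thm:isog}, a single example would give a dense set of examples in this family.

\begin{question}
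Does the analogue of Theorem \ref{thm:quot} hold for $\Diag(\omega,\omega,\omega^2,\omega^2,1)$?
\end{question}

The quotients by this automorphism are rational \cite[Theorem 3.2]{YYZ25}. Together with Theorem \ref{thm:quot}, a positive answer would show that all the threefolds of \cite[Theorem 1.1]{YYZ25} are stably rational (Remark \ref{rem:YYZ}).

\section{Two constructions for rational surfaces}
This section contains the two results on surfaces over nonclosed fields that we need. The first produces rational varieties (Theorem \ref{thm:dP4}), and the second produces stably birational pairs (Theorem \ref{thm:chatelet}).

\subsection{General set-up}
All fields have characteristic zero. For a variety $S$ over a field $K$, we write $\bar S$ for its base change to an algebraic closure $\bar K$, and we put $\Gamma=\Gal(\bar K/K)$. If $S$ is a del Pezzo surface, a \emph{root} is a class $r\in\Pic(\bar S)$ with $r^2=-2$ and $r\cdot K_S=0$. We use the following standard facts.
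\begin{enumerate}
\item[(a)] A smooth quartic del Pezzo surface with a $K$-point is $K$-unirational, so its $K$-points are dense \cite[Theorems 29.4 and 30.1]{Man86}.
\item[(b)] If $S$ is smooth, projective and geometrically integral, and $S(K)\neq\emptyset$, then a class in $\Pic(\bar S)$ fixed by an open subgroup of $\Gamma$ contains a divisor fixed by that subgroup.
\item[(c)] Every $K$-torus of dimension $2$ is $K$-rational \cite{Vos67}.
\end{enumerate}

We write $(u,v)$ for the class of a quaternion algebra in the Brauer group. Let $F$ be a field in which $-1$ is a square. Then signs in the entries may be ignored, $(u,u)=0$, and
\begin{equation}\label{eq:steinberg}
(u,v)=(u-v,\,uv)\qquad\text{for distinct } u,v\in F^*.
\end{equation}
We also need a version of \eqref{eq:steinberg} with a corestriction.

\begin{lemma}\label{lem:recip}
Let $F$ be as above, let $Q\in F[T]$ be monic and separable, and let $\vartheta$ be the class of $T$ in $F[T]/(Q)$. If $u,v\in F$ are distinct and $Q(u)Q(v)\neq0$, then
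$$\cores_{F[\vartheta]/F}(u-\vartheta,\,v-\vartheta)=(u-v,\,Q(u)Q(v)).$$
\end{lemma}
\begin{proof}
Apply Weil reciprocity \cite[Chapter 7]{GS06} to the symbol $\{T-u,T-v,Q(T)\}$ in $K^M_3(F(T))/2$. Its residues at $u$, at $v$ and along $Q=0$ are $\{u-v,Q(u)\}$, $\{v-u,Q(v)\}$ and $\{\vartheta-u,\vartheta-v\}$. As the three entries are monic, the residue at infinity is a multiple of $\{-1,-1\}$, which is zero modulo $2$. Hence the norms of the first three residues add up to zero, and we pass to the Brauer group.
\end{proof}

\subsection{The first construction: quartic del Pezzo surfaces}

\begin{theorem}\label{thm:dP4}
Let $S$ be a smooth quartic del Pezzo surface over $K$ with $S(K)\neq\emptyset$. Suppose that $\Gamma$ permutes three roots $r_1,r_2,r_3$ with $r_1+r_2+r_3=0$. Then $S\times\P^2$ is $K$-rational.
\end{theorem}
\begin{proof}
Let $M\subset\Pic(\bar S)$ be the lattice of rank $2$ spanned by the $r_i$, and let $T$ be the $K$-torus with character lattice $M$. We write $\chi^m$ for the character given by $m\in M$. By (c), it suffices to show that $S\times T$ is $K$-rational.

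\smallskip
Step 1. \emph{Four triples of lines.} The Weyl group $W(D_5)$ acts transitively on the root subsystems of type $A_2$. So we may write $\bar S$ as a blow-up of $\P^2$ at five points, with the usual classes $H,E_1,\dots,E_5$, in such a way that $M=\langle E_1-E_2,E_2-E_3\rangle$. The lines which are not orthogonal to $M$ are the twelve lines with classes
\begin{alignat*}{2}
B_{1k}&=E_k,&\qquad B_{2k}&=H-E_1-E_2-E_3+E_k,\\
C_{1k}&=H-E_4-E_k,&\qquad C_{2k}&=H-E_5-E_k,
\end{alignat*}
where $k=1,2,3$. Congruence modulo $M$ divides them into the four triples $B_1,B_2,C_1,C_2$. Hence $\Gamma$ permutes these triples.

For $i,j\in\{1,2\}$, the three divisors $B_{ik}+C_{jk}$ are fibres of a conic bundle
$$\pi_{ij}\colon\bar S\to\{z_1+z_2+z_3=0\}\subset\P^2,$$
which we normalize so that $B_{ik}+C_{jk}$ is the fibre $z_k=0$. The four morphisms $\pi_{ij}$ are distinct, since their fibres have distinct classes. Moreover, $(\pi_{11},\pi_{12})$ maps $\bar S$ birationally to $\P^1\times\P^1$, because it is given by the pencils $|H-E_4|$ and $|H-E_5|$.

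\smallskip
Step 2. \emph{An equivariant choice of divisors.} For a triple $\Theta$ and $m\in M$, let $D_\Theta(m)$ be the unique divisor of class $m$ supported on the lines of $\Theta$. By (b), we can choose divisors $R_i$ of class $r_i$ which $\Gamma$ permutes in the same way as the $r_i$. Put
$$D(m)=\sum_\Theta D_\Theta(m)+\sum_{i=1}^3(m\cdot r_i)R_i.$$
Then $D\colon M\to\Div(\bar S)$ is a $\Gamma$-equivariant homomorphism. We have $r_i\cdot r_j=1$ for $i\neq j$, and so $\sum_i(m\cdot r_i)r_i=-3m$. Thus $D(m)$ has class $4m-3m=m$.

\smallskip
Step 3. \emph{The map.} By (a), there is a point $p\in S(K)$ outside the lines and the supports of the $R_i$ such that the four points
$$\pi_{ij}(p)=(\lambda_{ij1}:\lambda_{ij2}:\lambda_{ij3})$$
are distinct. All $\lambda_{ijk}$ are nonzero. For lines $L,L'$ in the same triple, let $\varphi_{L/L'}$ be the rational function on $\bar S$ with divisor $L-L'-D([L-L'])$ and with value $1$ at $p$. The functions
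$$f_{L/L'}=\varphi_{L/L'}\,\chi^{[L-L']}$$
on $\bar S\times\bar T$ satisfy $f_{L/L'}f_{L'/L''}=f_{L/L''}$. They are therefore the ratios of the homogeneous coordinates of a rational map
$$(b_1,b_2,c_1,c_2)\colon\bar S\times\bar T\dashrightarrow\prod_\Theta\P(\bar K^\Theta)=(\P^2)^4,$$
whose four components correspond to $B_1,B_2,C_1,C_2$. This map is regular along $\{p\}\times\bar T$. It is $\Gamma$-equivariant if $\Gamma$ acts on the target semilinearly, permuting the coordinates as it permutes the lines.

Let $\one=(1,1,1)$. Projecting each factor from $\one$, we obtain a map
$$\Psi\colon S\times T\dashrightarrow\Pi$$
over $K$, where $\bar\Pi=\prod_\Theta\P(\bar K^\Theta/\bar K\one)$. By Galois descent for vector spaces, $\Pi$ is the Weil restriction of $\P^1$ from an \'etale $K$-algebra of degree $4$. So $\Pi$ is a $K$-rational fourfold. It remains to prove that $\Psi$ is generically injective over $\bar K$.

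\smallskip
Step 4. \emph{The inverse.} The function $b_{ik}c_{jk}/b_{ik'}c_{jk'}$ does not depend on the point of $\bar T$, has the same divisor as $(z_k/z_{k'})\circ\pi_{ij}$, and takes the value $1$ at $p$. Hence
\begin{equation}\label{eq:pi}
\pi_{ij}=(\lambda_{ij1}b_{i1}c_{j1}:\lambda_{ij2}b_{i2}c_{j2}:\lambda_{ij3}b_{i3}c_{j3}).
\end{equation}
By Step 1, the quadruple $(b_1,b_2,c_1,c_2)$ generically determines the point of $\bar S$, and then $b_1$ determines the point of $\bar T$. So we only have to recover this quadruple from the value of $\Psi$.

We multiply vectors coordinatewise and put $\lambda_{ij}(v)=\sum_k\lambda_{ijk}v_k$. Then $\lambda_{ij}(\one)=0$, and \eqref{eq:pi} gives $\lambda_{ij}(b_ic_j)=0$. Represent the value of $\Psi$ by vectors $\beta_1,\beta_2,\gamma_1,\gamma_2\in\bar K^3$. After scaling, $b_i=\tau_i\one+\beta_i$ and $c_j=\sigma_j\one+\gamma_j$ for unique scalars $\tau_i,\sigma_j$. The four bilinear equations become four linear equations for these scalars:
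\begin{equation}\label{eq:linear}
\lambda_{ij}(\gamma_j)\,\tau_i+\lambda_{ij}(\beta_i)\,\sigma_j=-\lambda_{ij}(\beta_i\gamma_j)\qquad(i,j\in\{1,2\}).
\end{equation}
Up to sign, the determinant of this system is
$$\Delta=\lambda_{11}(b_1)\lambda_{22}(b_2)\lambda_{12}(c_2)\lambda_{21}(c_1)-\lambda_{12}(b_1)\lambda_{21}(b_2)\lambda_{11}(c_1)\lambda_{22}(c_2).$$
On $\{p\}\times\bar T$ we have $b_1=b_2=u$ and $c_1=c_2=u^{-1}$, where $u$ runs through the points of $\P^2$ with nonzero coordinates. The equations $\lambda_{ij}(u)=0$ define four distinct lines, none of them a coordinate line, and the equations $\lambda_{ij}(u^{-1})=0$ define irreducible conics. At a general point of the line $\lambda_{11}(u)=0$, the first term of $\Delta$ therefore vanishes and the second does not. So $\Delta\neq0$ on a dense open subset of $\bar S\times\bar T$. There \eqref{eq:linear} has a unique solution, and hence $\Psi$ is birational.
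\end{proof}

\begin{corollary}\label{cor:dP4}
If a smooth quartic del Pezzo surface $S$ is stably rational over $K$, then $S\times\P^2$ is $K$-rational.
\end{corollary}
\begin{proof}
The surface has a $K$-point. If it is not minimal, then it is $K$-rational \cite{Man86}. Suppose that it is minimal. Stable rationality implies that $H^1(K',\Pic(\bar S))=0$ for all finite extensions $K'/K$. By the classification in \cite{KST89}, as presented in \cite[Proposition 4.1 and proof of Lemma 4.2]{TZ26}, the image of $\Gamma$ in $W(D_5)$ is then conjugate to a subgroup of a group $\langle g_1,g_2\rangle$ with
\begin{align*}
g_1(E_1,E_2,E_5)&=(H-E_1-E_4,\ H-E_4-E_5,\ H-E_2-E_4),\\
g_2(E_1,E_2,E_5)&=(H-E_1-E_2,\ H-E_2-E_5,\ H-E_1-E_5).
\end{align*}
Both generators permute the roots $E_1-E_2$, $E_2-E_5$, $E_5-E_1$. So Theorem \ref{thm:dP4} applies.
\end{proof}

\subsection{The second construction: a pair of Ch\^atelet surfaces}\label{ss:chatelet}
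In this subsection $K$ contains $\C$. Fix $a,c,\delta\in K$ with $\delta\neq0$ and $c\neq\pm2a^3$. The polynomial $P(T)=T^3-3a^2T+c$ is then separable. Let $E=K[T]/(P)$ and let $\theta\in E$ be the class of $T$. Consider the geometrically integral affine surfaces
\begin{equation}\label{eq:Spm}
S_\pm\colon\quad P(s)+(s\pm2a)w^2+\delta z^2=0.
\end{equation}

\begin{theorem}\label{thm:chatelet}
The varieties $S_+\times\P^5$ and $S_-\times\P^5$ are birational over $K$.
\end{theorem}

For a field $F\supset K$, we write $E_F=E\otimes_KF$. Brauer classes and conics over $E_F$ are understood factor by factor. We call a point $x=(s,w,z)\in S_\pm(F)$ \emph{generic} if $s$ and $z$ are algebraically independent over $K$. For such a point, put
\begin{equation}\label{eq:A}
A_\pm(x)=\bigl(\delta(s-\theta),\ \delta(s\pm2a)\bigr)\in\Br(E_F).
\end{equation}
Replacing $a$ by $-a$ preserves $P$ and exchanges the two signs. So the next two lemmas also hold with the signs exchanged. The first is a form of the rationality of torsors over Ch\^atelet surfaces, due to Colliot-Th\'el\`ene--Sansuc--Swinnerton-Dyer \cite{CTSSD87}. We include a proof in the form that we need.

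\begin{lemma}\label{lem:fibre}
Let $x_0\in S_+(F)$ be generic. Let $F_1$ be the function field of $S_+$ over $F$, and let $x\in S_+(F_1)$ be the tautological point. Then $A_+(x)-A_+(x_0)$ is the class of a conic $C$ over $E_{F_1}$. The function field of the Weil restriction $R_{E_{F_1}/F_1}C$ is purely transcendental of transcendence degree $5$ over $F$.
\end{lemma}
\begin{proof}
Put $d=\delta(2a^3-c)\in K^*$ and $\rho(s)=(s-\theta)/(s+2a)$. We have
\begin{equation}\label{eq:cheb}
\delta P(T)=\delta(T+2a)(T-a)^2-d.
\end{equation}
Taking $T=\theta$, we see that $\delta(\theta+2a)$ is a unit which equals $d$ up to a square. So \eqref{eq:steinberg} gives $A_+(x)=(d,\rho(s))$, and likewise $A_+(x_0)=(d,\rho(s_0))$. Next, $S_+$ is a conic bundle over the $s$-line. By \eqref{eq:cheb} and \eqref{eq:steinberg}, its Brauer class is
\begin{equation}\label{eq:conicclass}
\bigl(\delta P(s),\,\delta(s+2a)\bigr)=\bigl(d,\,P(s)(s+2a)\bigr)=\bigl(d,\,N_E\,\rho(s)\bigr),
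\end{equation}
where $N_E$ is the norm from $E$.

Since $\rho(s)=1-(\theta+2a)/(s+2a)$, we can write
$$\frac{\rho(s)}{\rho(s_0)}=1+t\eta,\qquad t=\frac1{s+2a}-\frac1{s_0+2a},\qquad \eta=-\frac{\theta+2a}{\rho(s_0)}\in E_F^*.$$
Let $L$ be the \'etale $F$-algebra $F[T]/(T^2-d)$, with conjugation $\xi\mapsto\bar\xi$. The class $A_+(x)-A_+(x_0)=(d,1+t\eta)$ is that of the conic $C$ with affine equation $\xi\bar\xi=1+t\eta$. Define an $F$-variety
$$Z=\{(t,\xi)\ :\ \xi\in E\otimes_KL,\ \ \xi\bar\xi=1+t\eta\}.$$
The field in the statement is the function field of the conic over $F(Z)$ with class \eqref{eq:conicclass}. This class equals
$$\bigl(d,N_E\,\rho(s_0)\bigr)+\bigl(d,N_E(\xi)\overline{N_E(\xi)}\bigr).$$
The first term vanishes because the fibre of $S_+$ over $s_0$ contains $x_0$. The second vanishes because its second entry is a norm from $L$. So the conic is split, and it suffices to prove that $Z$ is $F$-rational of dimension $4$.

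Over $\bar F$, the variety $Z$ is given by three equations $\xi_k\bar\xi_k=1+t\eta_k$ in seven variables. All its fibres over the $t$-line have dimension $3$, and the generic fibre is irreducible. Hence $Z$ is geometrically irreducible of dimension $4$. Projection from $\xi=1$ gives a rational map
$$Z\dashrightarrow R_{L/F}\,\P(E\otimes_KL)=R_{L/F}\,\P^2,\qquad (t,\xi)\mapsto[\xi-1].$$
The points above $[v]$ are given by $\xi=1+v/\tau$, where $\tau$ is invertible and
$$\bar\tau v+\tau\bar v+v\bar v\ \text{ is a scalar multiple of }\eta.$$
Over $\bar F$, the vectors $v,\bar v\in\bar F^3$ vary independently, and so do the scalars $\tau,\bar\tau$. For general $v,\bar v$, each of the triples $(v,\bar v,\eta)$, $(v\bar v,\bar v,\eta)$, $(v,v\bar v,\eta)$ is a basis of $\bar F^3$. So there is exactly one solution $(\tau,\bar\tau)$, and both of its entries are nonzero. Thus the projection is birational.
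\end{proof}

The second lemma compares the two surfaces. The substitution in its proof comes from the $3$-isogeny between their fibres over the $z$-line.

\begin{lemma}\label{lem:isogeny}
For every generic point $x\in S_+(F)$, there is a generic point $x'\in S_-(F)$ with $A_-(x')=A_+(x)$.
\end{lemma}
\begin{proof}
Write $x=(s,w,z)$ and put $Q(T)=P(T)+\delta z^2$. This polynomial is separable, as $z$ is transcendental over $K$. Let $\vartheta$ be the class of $T$ in $F[T]/(Q)$. We have $Q(\theta)=\delta z^2$ and $Q(s)=-(s+2a)w^2$. Let $\cores$ denote the corestriction from $E_F[T]/(Q)$ to $E_F$. Lemma \ref{lem:recip} and the projection formula give
$$\cores(\theta-\vartheta,\,s-\vartheta)=\bigl(s-\theta,\,\delta(s+2a)\bigr),\qquad \cores(\theta-\vartheta,\,s+2a)=\bigl(\delta,\,\delta(s+2a)\bigr).$$
Adding these, we obtain
\begin{equation}\label{eq:Acores}
A_+(x)=\cores\Bigl(\theta-\vartheta,\ \frac{s-\vartheta}{s+2a}\Bigr).
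\end{equation}

Put $m=Q(2a)\in F^*$. Since $Q(T)=(T-2a)(T+a)^2+m$, we have $m=(2a-\vartheta)(\vartheta+a)^2$. Define
$$s'=2a-\frac{3m(s+2a)}{R},\qquad R=4(s+a)^3+m.$$
This is a nonconstant function of $s$ over $K(z)$, so $s'$ and $z$ are algebraically independent over $K$. With $u=s+a$ and $v=\vartheta+a$, we compute
\begin{align*}
(s'-\vartheta)R&=(2a-\vartheta)(4u^3-3uv^2-v^3)=(2a-\vartheta)(s-\vartheta)(2u+v)^2,\\
(s'-2a)R&=-3(2a-\vartheta)(s+2a)v^2.
\end{align*}
Therefore
\begin{equation}\label{eq:square}
\frac{s'-\vartheta}{s'-2a}=\frac{s-\vartheta}{s+2a}\left(\frac{2u+v}{\sqrt{-3}\,v}\right)^2,
\end{equation}
and all factors are units in $F[T]/(Q)$. Taking norms to $F$, we see that $Q(s')/(s'-2a)$ equals $Q(s)/(s+2a)=-w^2$ up to a square. So there is $w'\in F$ such that $x'=(s',w',z)$ lies on $S_-$.

The points $x$ and $x'$ have the same coordinate $z$, and hence give the same polynomial $Q$. By \eqref{eq:Acores}, its analogue for $A_-$, and \eqref{eq:square}, we conclude that $A_-(x')=A_+(x)$.
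\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chatelet}]
Let $F_1=K(S_+\times S_-)$, and let $x_\pm\in S_\pm(F_1)$ be the two projections. Consider the $2$-torsion class
$$A=A_+(x_+)-A_-(x_-)\in\Br(E_{F_1}).$$
By Lemma \ref{lem:isogeny} with the signs exchanged, $A_-(x_-)=A_+(x_0)$ for a generic point $x_0$ of $S_+$ over $F=K(S_-)$. By Lemma \ref{lem:fibre}, $A$ is the class of a conic $C$, and the function field of $R_{E_{F_1}/F_1}C$ is purely transcendental of transcendence degree $5$ over $K(S_-)$. A conic is determined by its Brauer class, and $A=-A$. By symmetry, the same field is purely transcendental of transcendence degree $5$ over $K(S_+)$.
\end{proof}

\section{Proof of the main theorems}
We now fibre complex cubic hypersurfaces in cubic surfaces and apply the two constructions to the generic fibre. The following lemma makes the hypothesis of Theorem \ref{thm:dP4} easy to check.

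\begin{lemma}\label{lem:criterion}
Let $S$ be a smooth cubic surface over $K$ containing a $K$-line $\ell$, and let $S\to\P^1$ be the conic bundle given by projection from $\ell$. Let $\theta_1,\theta_2,\theta_3$ be the roots of a separable cubic polynomial over $K$. Suppose that, for $\{i,j,k\}=\{1,2,3\}$, the fibre over $\theta_i$ is a pair of lines $M_{ijk}\cup M_{ikj}$, and that $\Gamma$ acts on these six lines through its action on the indices. Then $S\times\P^2$ is $K$-rational.
\end{lemma}
\begin{proof}
Let $\Phi$ be the class of a fibre. The three classes $r_k=M_{ijk}+M_{jik}-\Phi$ are permuted by $\Gamma$. We have
$$r_3=M_{123}-M_{231},\qquad r_1=M_{231}-M_{312},\qquad r_2=M_{312}-M_{123}.$$
Each is the difference of two disjoint lines meeting $\ell$. So they are roots orthogonal to $\ell$, and their sum is zero. Contracting $\ell$ gives a quartic del Pezzo surface with a $K$-point, to which Theorem \ref{thm:dP4} applies.
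\end{proof}

Recall that a cubic surface containing a line $\ell$ is smooth if it is smooth along $\ell$ and the quintic discriminant of the conic bundle has distinct roots. Recall also that the roots of $T^3+pT+q$ satisfy
\begin{equation}\label{eq:diff}
(\theta_j-\theta_k)^2=-3\theta_i^2-4p.
\end{equation}
Tschinkel--Zhang use this identity in \cite[Proposition 5.1]{TZ26}, and the following equation is modelled on their example.

\begin{theorem}\label{thm:family}
Let $n\geq3$ and let $X\subset\P^{n+1}$ be the cubic hypersurface defined by
\begin{equation}\label{eq:family}
F=x_1^3-3x_1x_4x_5+x_1x_2x_3+x_2^2x_4+x_3^2x_5+h(x_4,\dots,x_{n+2}),
\end{equation}
where $h$ is any cubic form. Then $X\times\P^2$ is rational.
\end{theorem}
\begin{proof}
Set $x_5=1$ and $K=\C(x_4,x_6,\dots,x_{n+2})$, and write $u=x_4$. The function field of $X$ is that of the cubic surface $S$ over $K$ with affine equation
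$$P(x_1)+ux_2^2+x_1x_2x_3+x_3^2=0,\qquad P(T)=T^3-3uT+h.$$
The planes $x_1={\rm const}$ meet in a line $\ell\subset S$ at infinity. The surface is smooth along $\ell$, since $x_2x_3$ and $ux_2^2+x_3^2$ have no common zero on $\ell$. The discriminant of the conic bundle is $(x_1^2-4u)P(x_1)$. Up to constants, both the discriminant of $P$ and the resultant of the two factors equal $h^2-4u^3$. This is nonzero because $u$ is not a square in $K$. So $S$ is smooth.

By \eqref{eq:diff}, the roots of $P$ satisfy $(\theta_j-\theta_k)^2=-3(\theta_i^2-4u)$. Hence the fibres over these roots consist of the lines
$$M_{ijk}\colon\quad x_1=\theta_i,\qquad\sqrt{-3}\,(2x_3+\theta_ix_2)=(\theta_j-\theta_k)x_2.$$
By Lemma \ref{lem:criterion}, $S\times\P^2$ is rational over $K$, and $K$ is purely transcendental over $\C$.
\end{proof}

\begin{lemma}\label{lem:moduli}
For general $h$, the cubic \eqref{eq:family} is smooth. For $n=3$, the smooth members sweep out a locus of dimension $3$ in the moduli space of cubic threefolds.
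\end{lemma}
\begin{proof}
Subscripts on $F$ and $h$ denote partial derivatives. Adding cubes of new variables preserves smoothness, so for the first statement we may take $n=3$ and $h=x_4^3-x_5^3$. A singular point with $x_2=x_3=0$ would be a singular point of the smooth plane cubic $x_1^3+x_4^3-x_5^3-3x_1x_4x_5=0$. At any other singular point, the equations $F_2=F_3=0$ give $(x_1,x_4,x_5)=\kappa(-2x_2x_3,x_3^2,x_2^2)$ for some $\kappa$. Then
\begin{gather*}
F_1=x_2x_3(9\kappa^2x_2x_3+1),\\
F_4=x_2^2(6\kappa^2x_2x_3+1)+3\kappa^2x_3^4,\qquad F_5=x_3^2(6\kappa^2x_2x_3+1)-3\kappa^2x_2^4.
\end{gather*}
If $x_2x_3=0$, then $F_4$ or $F_5$ is nonzero. Otherwise $9\kappa^2x_2x_3=-1$, and $F_4=F_5=0$ gives $x_2^3=x_3^3=-x_2^3$, a contradiction.

Now let $n=3$ and let $F$ be smooth. The kernel of the Kodaira--Spencer map of the family consists of the binary cubics $g(x_4,x_5)$ of the form $\sum L_iF_i$, with $L_i$ linear. We average such an expression over the involution $(x_2,x_3)\mapsto(-x_2,-x_3)$. We may then assume that $L_1,L_4,L_5$ involve only $x_1,x_4,x_5$, and that $L_2=-ax_2-bx_3$ and $L_3=-cx_2-dx_3$ for constants $a,b,c,d$. The vanishing of the terms involving $x_2,x_3$ means that
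$$L_1=(a+d)x_1+2bx_4+2cx_5,\qquad L_4=cx_1+2ax_4,\qquad L_5=bx_1+2dx_5.$$
What remains is
$$g=L_1(3x_1^2-3x_4x_5)+L_4(h_4-3x_1x_5)+L_5(h_5-3x_1x_4).$$
The coefficients of $x_1^3$, $x_1^2x_4$ and $x_1^2x_5$ give $a+d=b=c=0$, and then $g=2a(x_4h_4-x_5h_5)$. So the kernel has dimension $1$ in the $4$-dimensional space of binary cubics. The map to the moduli space therefore has generic rank $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:family} and Lemma \ref{lem:moduli}, there is a $3$-dimensional family of smooth cubic threefolds $X$ with $X\times\P^m$ rational for all $m\geq2$. For every smooth cubic threefold, $X$ is irrational by \cite{CG72}, and $X\times\P^1$ is irrational by \cite[Theorem 1.1]{GX26}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
Put $a=-l/6$ and $g=h/2-2a^3$. We first bring both equations into the shape \eqref{eq:Spm}. The linear forms $u_j=2a+\omega^jx_1+\omega^{-j}x_2$, for $j=0,1,2$, have sum $6a$ and product $x_1^3+x_2^3+lx_1x_2+8a^3$. We replace $x_1,x_2$ by coordinates $s,w$ such that $u_0=2(s+2a)$ and $u_1,u_2=a-s\pm\sqrt{-1}\,w$. For $X'$, we put $x_1,x_2=s+a\pm\sqrt{-1}\,w$. After division by $2$, the equations become
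\begin{align*}
X\colon\quad&s^3-3a^2s+(s+2a)w^2+g=0,\\
X'\colon\quad&s^3-3a^2s+(s-2a)w^2+g=0.
\end{align*}
If the form $a$ is zero, then $X\cong X'$. So assume that it is nonzero.

The hypersurface $\{g=0\}\subset\P^{n-1}$ has no singular point on $\{a=0\}$, since such a point would give a singular point of $X$ with $s=w=0$. As $n\geq3$, we can choose a point of $\P^{n-1}$ with $a=g=0$. Take coordinates $(z,y_1,\dots,y_{n-1})$ in which this point is $(1:0:\dots:0)$. Then $a$ depends only on $y$, and
$$g=\delta(y)z^2+q(y)z+c_0(y),$$
where the linear form $\delta$ is nonzero because the chosen point is smooth. Set $y_1=1$ and $K=\C(y_2,\dots,y_{n-1})$. After translating $z$ by an element of $K$, we have $g=\delta z^2+c$ with $c\in K$.

We claim that $c\neq\pm2a^3$. Otherwise $g\mp2a^3$ would have a double root as a polynomial in $z$. By Gauss's lemma, this cubic form would be divisible by the square of a linear form $\mu$. Then $\{g=0\}$ would be singular along the nonempty set $\{a=\mu=0\}$, a contradiction.

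Thus the function fields of $X$ and $X'$ are those of the surfaces $S_+$ and $S_-$ of Subsection \ref{ss:chatelet}. The result follows from Theorem \ref{thm:chatelet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isog}]
For the first statement, it suffices to treat an isogeny of degree $3$, that is, the quotient of $C_f$ by a group of translations of order $3$. We can choose coordinates such that $f=x_1^3+x_2^3+x_3^3+tx_1x_2x_3$ and this group is generated by $\Diag(\omega,\omega^2,1)$; see \cite{AD09}. The map $(x_1:x_2:x_3)\mapsto(x_1^2/x_2:x_2^2/x_1:x_3)$ identifies the quotient curve with the plane cubic defined by
$$f''=x_1x_2(x_1+x_2+tx_3)+x_3^3.$$
Smooth complex ternary cubic forms which define isomorphic curves are linearly equivalent. So $X_{f'}\cong X_{f''}$, and Theorem \ref{thm:quot} applies with $l=tx_3$.

If $\gamma\in{\rm SL}_2(\Z[1/3])$, then the elliptic curves with periods $\tau$ and $\gamma\tau$ are related by an isogeny whose degree is a power of $3$. The group ${\rm SL}_2(\Z[1/3])$ is dense in ${\rm SL}_2(\R)$, since its closure contains all upper and lower unipotent matrices. This proves the density statement.

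Finally, let $h$ be a sum of cubes. The monomial $x_1x_2x_3$ is not in the Jacobian ideal of the Fermat form. So the map from the smooth locus of the $t$-line to the moduli space of cubic $n$-folds is nonconstant, and hence has finite fibres. A dense subset therefore contains infinitely many isomorphism classes. For $n=3$, non-isomorphic smooth cubics are not birational \cite{CG72}.
\end{proof}

Used together, the two constructions give further stably rational cubics.

\begin{corollary}\label{cor:second}
Let $n\geq3$ and let $h(x_4,\dots,x_{n+2})$ be a general cubic form. Then the cubics
\begin{align*}
X&=\{x_1^3+x_2^3+(x_4-3x_3)x_1x_2+x_3^3+h=0\},\\
X'&=\{x_1x_2(x_1+x_2-3x_3+x_4)+x_3^3+h=0\}
\end{align*}
are smooth, and $X\times\P^2$ and $X'\times\P^5$ are rational.
\end{corollary}
\begin{proof}
Taking partial derivatives shows that each cubic in \eqref{eq:pair} is smooth if and only if, in the notation used there, both $h$ and $h+l^3/27$ are smooth. Here these two forms are
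$$x_3^3+h\qquad\text{and}\qquad x_4(x_3-x_4/6)^2+x_4^3/108+h.$$
They are smooth when $h$ is the sum of the cubes of its variables, and hence for general $h$. By Theorem \ref{thm:quot}, it remains to treat $X\times\P^2$.

Set $x_4=9$ and $K=\C(x_5,\dots,x_{n+2})$, so that $h\in K\setminus\C$. In the coordinates $y_j=x_3+\omega^jx_1+\omega^{-j}x_2$, we obtain the cubic surface
$$y_0y_1y_2+y_0^2+y_1^2+y_2^2-y_0y_1-y_0y_2-y_1y_2+h=0$$
over $K$. It is smooth along the line at infinity of the planes $y_0={\rm const}$. With $t=y_0$, $\sigma=y_1+y_2$ and $\eta=y_1-y_2$, the conic bundle is
$$(t+1)\sigma^2-(t-3)\eta^2-4t\sigma+4(t^2+h)=0.$$
Its discriminant has five distinct roots: $3$, $\infty$, and the roots $\theta_i$ of $T^3+hT+h$. So the surface is smooth. By \eqref{eq:diff}, we have $(\theta_j-\theta_k)^2=\theta_i^2(\theta_i-3)/(\theta_i+1)$. The fibres over the $\theta_i$ therefore consist of the lines
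$$M_{ijk}\colon\quad t=\theta_i,\qquad\theta_i\Bigl(\sigma-\frac{2\theta_i}{\theta_i+1}\Bigr)=(\theta_j-\theta_k)\eta,$$
and Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{remark}\label{rem:YYZ}
The smooth threefolds of \cite[Theorem 1.1]{YYZ25} have equations
$$x_1x_3(x_1+x_3+tx_2)+x_4x_5(x_4+x_5+t'x_2)+x_2^3=0.$$
Two applications of Theorem \ref{thm:quot} show that such a threefold is stably birational to
$$x_1^3+x_2^3+x_3^3+x_4^3+x_5^3+tx_1x_2x_3+t'x_2x_4x_5=0.$$
Thus the quotient of degree $9$ in \cite[Theorem 3.1]{YYZ25} preserves the stable birational type. The second cubic has an automorphism conjugate to $\Diag(\omega,\omega,\omega^2,\omega^2,1)$, whose rational quotient lies between the two cubics.
\end{remark}

\begin{thebibliography}{BCTSSD85}

\bibitem[AD09]{AD09} M. Artebani and I. Dolgachev, \emph{The Hesse pencil of plane cubic curves}, Enseign. Math. (2) \textbf{55} (2009), 235--273.

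\bibitem[BCTSSD85]{BCTSSD85} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. (2) \textbf{121} (1985), 283--318.

\bibitem[CG72]{CG72} C. H. Clemens and P. A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[CT17]{CT17} J.-L. Colliot-Th\'el\`ene, \emph{${\rm CH}_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales}, Algebr. Geom. \textbf{4} (2017), 597--602.

\bibitem[CTS87]{CTS87} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles. II}, Duke Math. J. \textbf{54} (1987), 375--492.

\bibitem[CTSSD87]{CTSSD87} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces. I, II}, J. Reine Angew. Math. \textbf{373} (1987), 37--107; \textbf{374} (1987), 72--168.

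\bibitem[EdGFS25]{EdGFS25} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[GS06]{GS06} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[GX26]{GX26} T. Gong and S. Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642.

\bibitem[KST89]{KST89} B. Kunyavski\u{\i}, A. Skorobogatov and M. Tsfasman, \emph{Del Pezzo surfaces of degree four}, M\'em. Soc. Math. France (N.S.) \textbf{37} (1989).

\bibitem[Man86]{Man86} Yu. I. Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[SB04]{SB04} N. I. Shepherd-Barron, \emph{Stably rational irrational varieties}, The Fano Conference, Univ. Torino, 2004, 693--700.

\bibitem[TZ26]{TZ26} Yu. Tschinkel and Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

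\bibitem[Voi17]{Voi17} C. Voisin, \emph{On the universal ${\rm CH}_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\bibitem[Voi26]{Voi26} C. Voisin, \emph{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

\bibitem[Vos67]{Vos67} V. E. Voskresenski\u{\i}, \emph{On two-dimensional algebraic tori. II}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{31} (1967), 711--716.

\bibitem[YYZ25]{YYZ25} S. Yang, X. Yu and Z. Zhu, \emph{Nonrational varieties with unirational parametrizations of coprime degrees}, arXiv preprint, August 2025.

\end{thebibliography}

\end{document}
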